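\documentclass[11pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\HP}{\mathit{HP}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\SL}{\mathrm{SL}(2,\CC)}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

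\title{The Cartan involution on sheaf-theoretic $\SL$ Floer cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the Cartan involution to compare Abouzaid and Manolescu's sheaf-theoretic $\SL$ Floer cohomology with $\SU(2)$ gauge theory. We show that their invariant detects the three-sphere, answering a question of theirs. We also show that for every $\ZZ/2\ZZ$-homology sphere, the mod two dimension of the framed invariant is at least that of framed instanton homology. Neither result assumes anything about the singularities of the representation variety. The inequality comes from a localization theorem for complexified Lagrangian intersections, whose hypothesis is a mod two weakening of the stable normal real polarizations of Alishahi, Hendricks, and Mak.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Sheaf-theoretic $\SL$ Floer cohomology, introduced by Abouzaid and Manolescu \cite{AM}, assigns two graded abelian groups $\HP^*(Y)$ and $\HP^*_\#(Y)$ to a closed, connected, oriented three-manifold $Y$. A Heegaard splitting presents the irreducible $\SL$ characters of $\pi_1(Y)$ as the intersection of two complex Lagrangians. Such an intersection carries a perverse sheaf of vanishing cycles \cite{BBDJS,Bussi}, and $\HP^*(Y)$ is its hypercohomology. The framed group $\HP^*_\#(Y)$ is obtained in the same way from $\Hom(\pi_1(Y),\SL)$. C\^ot\'e and Manolescu \cite{CM} defined similar groups $\HP^*_\tau(K)$ for a knot $K$, using characters with meridional trace $\tau\in(-2,2)$.

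These groups are accessible when the character scheme is smooth or finite. They have been computed for Brieskorn spheres \cite{AM} and for surgeries on certain knots \cite{Neithalath,DKS}. In general, however, character schemes of three-manifolds can be very singular \cite{KapM}, and a nonzero perverse sheaf on an affine variety may have no cohomology at all. Zentner \cite{Zentner} proved that every integer homology sphere other than $S^3$ has an irreducible $\SL$ character, and Abouzaid and Manolescu asked whether $\HP^*$ likewise detects $S^3$. Our first theorem says that it does.

\begin{theorem}\label{thm:detect}
Let $Y$ be a closed, connected, oriented three-manifold.
\begin{enumerate}
\item If $Y$ is an integer homology sphere, then $\HP^*(Y)=0$ if and only if $Y\cong S^3$.
\item For arbitrary $Y$, we have $\HP^*_\#(Y)\cong\ZZ$ if and only if $Y\cong S^3$.
\item A knot $K\subset S^3$ has $\HP^*_{\tau=0}(K)=0$ if and only if it is the unknot.
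\end{enumerate}
\end{theorem}

As far as we know, the analog of (1) for Floer's instanton homology is open. Our second theorem relates the $\SL$ theory to framed instanton homology $I^\#(Y)$. Let $\FF$ be the field with two elements. The space $R(Y)=\Hom(\pi_1(Y),\SU(2))$ is the intersection of two real Lagrangians, and we write $I^\#_\loc(Y)$ for the sum of the local Floer cohomologies, over $\FF$, of its components.

\begin{theorem}\label{thm:instanton}
Suppose that $H_1(Y;\FF)=0$. There is a spectral sequence starting from
\[ \HP^*_\#(Y;\FF)\otimes\FF[\theta,\theta^{-1}] \]
whose limit is isomorphic, as an ungraded module, to $I^\#_\loc(Y)\otimes\FF[\theta,\theta^{-1}]$. Moreover,
\[ \dim \HP^*_\#(Y;\FF)\ \geq\ \dim I^\#_\loc(Y)\ \geq\ \dim I^\#(Y;\FF). \]
\end{theorem}

For smooth representation schemes this reduces to the classical Smith and Morse--Bott inequalities. The content of the theorem is that smoothness is not needed.

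Our strategy is borrowed from the work of Alishahi, Hendricks, and Mak on symplectic Khovanov--Rozansky homology \cite{AHM}. They exhibit the theory for a smaller structure group as the fixed set of an involution of the larger group. Extending results of Seidel--Smith \cite{SS} and Large \cite{Large}, they show that Floer cohomology localizes when the normal polarization of the fixed set is \emph{stably real}: after stabilization, the normal bundles of the two fixed Lagrangians are homotopic to one global Lagrangian subbundle. They verify this by expressing the tangent bundle in $K$-theory through bundles of endomorphisms, and by observing that the remaining obstruction lies in a group $K^{-1}$ which vanishes.

We apply this plan to the Cartan involution of $\SL$, whose fixed subgroup is $\SU(2)$. The general setting is as follows. A \emph{real triple} $(X,\LL_0,\LL_1)$ consists of a complex symplectic manifold $(X,\Omega)$ and two closed complex Lagrangian submanifolds, equipped with an antiholomorphic involution $\sigma$ which preserves both Lagrangians and satisfies $\sigma^*\Omega=\overline\Omega$. Thus $\sigma$ is symplectic for $\re\Omega$. The fixed sets form a real analytic symplectic manifold $(M,\omega)$ with Lagrangians $L_0,L_1$. Multiplication by $\sqrt{-1}$ identifies their normal polarization with $(TM,TL_0,TL_1)$, up to the sign of the form. We write $S=\LL_0\cap\LL_1$, and $P$ for the perverse sheaf on $S$ with coefficients in $\FF$.

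Two things have to change. First, $H^*(S;P)$ is not defined by holomorphic curves, so we need a localization theorem which starts from a sheaf and ends in Floer theory. Second, the relevant group $K^{-1}$ does not vanish, and we do not know whether our polarization is stably real. We therefore ask only that it become stably real after pullback along a map which has a section in mod two homology. We call such a polarization \emph{stably real modulo two}; see Definition~\ref{def:mod2}.

\begin{theorem}\label{thm:localization}
Let $(X,\LL_0,\LL_1)$ be a real triple with $L_0$ and $L_1$ compact. Suppose that its normal polarization is stably real modulo two along every component $C$ of $L_0\cap L_1$. Then there is a spectral sequence
\[ H^*(S;P)\otimes\FF[\theta,\theta^{-1}]\ \rightrightarrows\ \bigoplus_C \HF_\loc(L_0,L_1;C)\otimes\FF[\theta,\theta^{-1}]. \]
\end{theorem}

For the triple which defines $\HP^*_\#(Y)$, we show that the obstruction in $K^{-1}(R(Y))$ lies in the image of the Adams operation $\psi^2$. This gives the following.

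\begin{theorem}\label{thm:real}
If $H_1(Y;\FF)=0$, then the normal polarization of the real triple defining $\HP^*_\#(Y)$ is stably real modulo two along every component of $R(Y)$.
\end{theorem}

Theorem~\ref{thm:instanton} does not imply Theorem~\ref{thm:detect}, since a component of $R(Y)$ can have zero local Floer cohomology. In degree zero, however, the fixed set makes a second contribution, which needs no hypothesis on the polarization and never vanishes.

\begin{theorem}\label{thm:zero}
Let $(X,\LL_0,\LL_1)$ be a real triple. Suppose that $S$ embeds as a closed analytic subset of some $\CC^r$ in such a way that $\sigma$ is complex conjugation. Then $\dim H^0(S;P)$ is at least the number of compact components of $L_0\cap L_1$.
\end{theorem}

We deduce Theorem~\ref{thm:detect} from this bound, geometrization, and existence theorems for $\SU(2)$ representations due to Lidman, Pinz\'on-Caicedo, and Zentner \cite{LPZ} and to Kronheimer and Mrowka \cite{KM}.

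\begin{remark}
Several other ingredients have earlier sources. Smith theory for sheaves was developed by Treumann \cite{Treumann}. The doubling construction in Section~\ref{sec:floer-sheaf} follows Guillermou \cite{Guillermou} and Ganatra--Pardon--Shende \cite{GPS}. A different way to handle Lagrangians without generating functions appears in \cite{ACGK}. The class behind Theorem~\ref{thm:zero} is a version of the real integration cycle in Witten's analytic continuation of Chern--Simons theory \cite{Witten}. Its local nonvanishing, Lemma~\ref{lem:nonzero}, is a mod two topological relative of Palamodov's conjecture on oscillatory integrals; see \cite{Jeddi}.
\end{remark}

\subsection*{Conventions}
\begin{itemize}
\item Sheaves, cohomology, and Floer cohomology have coefficients in $\FF$ unless otherwise indicated. The groups $\HP^*$ without a coefficient are integral. Functors on sheaves are derived.
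\item For a locally closed set $A$, we write $\FF_A$ for the constant sheaf on $A$ extended by zero. Microsupports and simple sheaves are as in \cite{KS}.
\item The class $\theta$ generates $H^1(B(\ZZ/2\ZZ))$. We do not track gradings on the limits of spectral sequences.
\end{itemize}

\subsection*{Organization}
Section~\ref{sec:localization} recalls the sheaf $P$, expresses local Floer cohomology as sheaf cohomology, and proves Theorem~\ref{thm:localization}. Section~\ref{sec:construction} recalls the construction of Abouzaid and Manolescu. In Section~\ref{sec:cartan} we study the Cartan involution and prove Theorems~\ref{thm:real} and~\ref{thm:instanton}. In Section~\ref{sec:zero} we prove Theorems~\ref{thm:zero} and~\ref{thm:detect}.

\section{Localization for complexified Lagrangian intersections}\label{sec:localization}

\subsection{Background and existing results}\label{sec:background}

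We first recall the d-critical structure on $S$ \cite{Joyce,Bussi}. For each local embedding of $S$ in a complex manifold $V$, with ideal $I$, this structure specifies a function on $V$ modulo $I^2$. These functions are compatible with restriction, and any one of them determines the others. For $V=\LL_1$, one identifies $X$ locally with $T^*\LL_0$ and takes the primitive of the Liouville form on $\LL_1$ which vanishes at the points of $S$. The identification does not matter, since two such Liouville forms differ by the differential of a function vanishing to second order on $\LL_0$.

A \emph{critical chart} is a pair $(V,f)$ in which $f$ represents this structure and the scheme $\Crit f$ is the given open subset of $S$. A holomorphic generating function for $\LL_1\subset T^*\LL_0$, with or without auxiliary variables, restricts to the above primitive on its fibrewise critical set once its constant is normalized. It is therefore a critical chart. Put
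\[ \phi_f=\Gamma_{\{\re f\geq0\}}\bigl(\FF_V[\dim_\CC V]\bigr)\big|_{\Crit f}. \]
For a nondegenerate quadratic form $Q$ we have $\phi_Q=\FF$. The inclusion of $\{\re f\geq0\}\times\{\re Q\geq0\}$ in $\{\re(f+Q)\geq0\}$ induces the Thom--Sebastiani isomorphism \cite{Massey}
\begin{equation}\label{eq:TS}
\phi_f=\phi_f\boxtimes\phi_Q\longrightarrow\phi_{f+Q}.
\end{equation}

\begin{theorem}[{\cite[Theorems 5.4 and 6.9]{BBDJS}, \cite{Bussi}}]\label{thm:P}
There is a perverse sheaf $P$ on $S$ with an isomorphism $P|_{\Crit f}\cong\phi_f$ for each critical chart. These isomorphisms are compatible with open embeddings of charts, and the transition from $(V,f)$ to $(V\times\CC^m,f+Q)$ is \eqref{eq:TS}. These properties determine $P$ up to unique isomorphism. Moreover, $P$ is Verdier self-dual.
\end{theorem}

Over $\ZZ$ the construction also involves a choice of orientation. This contributes only signs, so the mod two reduction of the integral sheaf is $P$. We call a chart \emph{real} if $\sigma$ extends to an antiholomorphic involution of $V$ with $f\circ\sigma=\overline f$.

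\begin{lemma}\label{lem:P}
\begin{enumerate}
\item Replacing $\re$ by $\im$ in the description above produces a sheaf isomorphic to $P$.
\item For a complex manifold $Z$, the sheaf of $(X\times T^*Z,\LL_0\times Z,\LL_1\times Z)$ is $P\boxtimes\FF_Z[\dim_\CC Z]$.
\item The sheaf $P$ is $\sigma$-equivariant, and $P|_{\Crit f}\cong\phi_f$ is equivariant for every real chart. The identification in (2) is equivariant when $Z$ has a real structure.
\end{enumerate}
\end{lemma}

\begin{proof}
The half-planes $\{\re(e^{\sqrt{-1}s}f)\geq0\}$ define a complex on $\Crit f\times\RR$. By the Milnor fibration it is constant in $s$. The maps \eqref{eq:TS} are defined for the whole family, so transport in $s$ commutes with them. This proves (1). For (2), the charts $(V\times Z,f)$ cover $S\times Z$, and their transition maps are pulled back from $S$.

For (3), the involution carries a chart $(V,f)$ to the conjugate chart $(\overline V,\overline f)$. Both $\phi_f$ and \eqref{eq:TS} depend only on underlying spaces and real parts, so they are unchanged. The uniqueness in Theorem~\ref{thm:P} gives an isomorphism $\sigma^*P\cong P$ which satisfies the cocycle condition and the stated compatibilities. Since perverse sheaves satisfy descent, this makes $P$ an object of the equivariant derived category.
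\end{proof}

Next we recall local Floer cohomology \cite{Floer,Pozniak}. Let $C$ be a compact, open subset of a Lagrangian intersection $L_0\cap L_1$. Suppose that near $C$ the symplectic form has a primitive whose restrictions to $L_0$ and $L_1$ are differentials of functions agreeing on $C$. After a small Hamiltonian perturbation, a Floer strip between points near $C$ either stays near $C$ and has small energy, or has energy above a fixed constant. Strips of the first kind define $\HF_\loc(L_0,L_1;C)$. We use the following standard properties.
\begin{itemize}
\item[(L1)] Its dimension is unchanged by a deformation through such pairs with the same intersection $C$, by taking the product with two transverse lines in $\RR^2$, and by reversing the symplectic form.
\item[(L2)] For exact Lagrangians in a cotangent bundle, conic at infinity, whose entire intersection is $C$, it equals $\HF(L_0,L_1)$.
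\item[(L3)] For closed, simply connected Lagrangians in a closed monotone manifold, with minimal Maslov number at least three, the action filtration gives
\[ \dim\HF(L_0,L_1)\leq\sum_C\dim\HF_\loc(L_0,L_1;C) \]
whenever $L_0\cap L_1$ is a finite disjoint union of such sets $C$.
\end{itemize}

We also need two results about Lagrangians in cotangent bundles.

\begin{theorem}[{\cite{NZ,Nadler}, \cite[Theorem 1.1 and Section 6]{GPS}}]\label{thm:NZ}
Let $B$ be a closed manifold. Let $K\subset T^*B$ be a properly embedded exact Lagrangian which is conic at infinity and has zero Maslov class. Then $K$ determines a bounded complex $\cF_K$ on $B$, with stalks $\HF(T^*_bB,K)$. Away from the zero section, the microsupport of $\cF_K$ is the cone on the Legendrian boundary of $K$, and $\cF_K$ is simple along it. If $K$ and $K'$ have disjoint boundaries, then $\dim\Hom^*(\cF_{K'},\cF_K)=\dim\HF(K',K)$.
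\end{theorem}

The references take the boundaries to be subanalytic. This can be arranged by a small contact isotopy, and the sheaves are carried back by \cite{GKS}.

\begin{theorem}[\cite{Giroux,Latour}]\label{thm:GL}
Let $\Lambda\subset T^*N$ be an exact Lagrangian whose stable Gauss map $\Lambda\to U/O$ is null-homotopic. Then $\Lambda$ has a generating function $f$ on an open subset of $N\times\RR^k$. That is, $\Xi=\{\partial_vf=0\}$ is cut out transversely, and $(x,v)\mapsto(x,\partial_xf)$ identifies $\Xi$ with $\Lambda$.
\end{theorem}

If $\Lambda$ is real analytic, we may take $f$ to be real analytic. Indeed, approximate the map $\Lambda\cong\Xi\to\RR^k$ by an analytic one. The one-jet of $f$ along the new $\Xi$ is then prescribed and analytic. Extend it using an analytic tubular neighborhood, and add an analytic approximation of the normal quadratic term. Transversality is an open condition, so the result generates $\Lambda$ on a neighborhood of $\Xi$.

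\subsection{Local Floer cohomology as sheaf cohomology}\label{sec:floer-sheaf}

Fix a real triple with $L_0,L_1$ compact, and a component $C$ of $L_0\cap L_1$. Identify a neighborhood of $L_0$ analytically with a neighborhood of the zero section in $T^*L_0$. Choose a neighborhood $\Lambda$ of $C$ in $L_1$ which deformation retracts to $C$ and meets $L_0$ only in $C$. Since $C$ is analytic, every path in $C$ is homotopic to a piecewise smooth one, along which $p\,dx$ vanishes. Hence $p\,dx|_\Lambda=da$ for a function $a$ vanishing on $C$, and $\HF_\loc(L_0,L_1;C)$ is defined.

Let $t$ be the coordinate on a long circle $S^1$, and consider the conic Lagrangian
\[ \operatorname{cone}(\Lambda)=\{(x,-\tau p;\,a(x,p),\tau):(x,p)\in\Lambda,\ \tau>0\}\subset T^*L_0\times T^*S^1. \]
For a complex $\cF$ on a product with $S^1$ or $\RR$, write $\phi_t\cF=\Gamma_{\{t\geq0\}}(\cF)|_{t=0}$.

\begin{proposition}\label{prop:mu}
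Suppose that $\Lambda$ has zero Maslov class. After shrinking $\Lambda$, there is a bounded complex $\cF$ on $L_0\times S^1$ with the following properties.
\begin{enumerate}
\item The set $\operatorname{cone}(\Lambda)$ is open in the microsupport of $\cF$, and $\cF$ is simple along it.
\item The complex $\mu=\phi_t\cF$ is supported on $C$, and $\dim H^*(C;\mu)=\dim\HF_\loc(L_0,L_1;C)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Use $a$ to lift $\Lambda$ to a Legendrian in $J^1L_0$. We first close it up. Identify a neighborhood of it with a neighborhood of the zero section in $J^1\Lambda$, preserving contact forms. Choose $h\colon\Lambda\to\RR$ such that $h=1$ near $C$, zero is a regular value, and $\{h\geq0\}$ is compact. For small $\epsilon>0$, the front $\epsilon(1\pm h^{3/2})$ defines a closed embedded Legendrian $\widehat\Lambda\subset J^1L_0$. Its Maslov class is pulled back from $\Lambda$, so it vanishes. Near $C$ its two sheets are $\Lambda$ and the vertical translate of $\Lambda$ by $2\epsilon$. By compactness, its only points with $p=0$ are the copies of $C$ at heights $0$ and $2\epsilon$.

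Choose $\delta<\epsilon$ shorter than every Reeb chord of $\widehat\Lambda$. In the half-plane $\{(t,\tau):\tau>0\}$ take two U-shaped curves. The first, $\Gamma$, consists of vertical rays at $t=0$ and $t=\delta$, joined within $[0,\delta]\times(0,1/2)$. The second, $\Gamma'$, has vertical ends at $t=\pm\delta/2$, lies in $[-\delta/2,\delta/2]\times[1,\infty)$, and agrees with $\{\tau=1\}$ near $t=0$. They meet only at $(0,1)$. Set
\[ K=\{(x,-\tau p;\,z+t,\tau):(x,p,z)\in\widehat\Lambda,\ (t,\tau)\in\Gamma\},\qquad K'=L_0\times\Gamma'. \]
These Lagrangians satisfy the hypotheses of Theorem~\ref{thm:NZ}, and $K\cap K'=C\times\{(0,1)\}$. Near this set, consider the family
\[ K_u=\{(x,-(1+us)p;\,u\,a(x,p),1+s):(x,p)\in\Lambda,\ |s|\text{ small}\},\qquad 0\leq u\leq1. \]
The Liouville form restricts to $(u-1)\,da$ on $K_u$, and $K_u\cap K'$ is independent of $u$. We have $K_1=K$, while $K_0$ is the product of the antipodal image of $\Lambda$ with a vertical line. By (L1) and (L2),
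\[ \dim\HF(K',K)=\dim\HF_\loc(L_0,L_1;C). \]

Let $\cF=\cF_K$, and shrink $\Lambda$ into $\{h=1\}$. Then (1) holds. The complex $\cF_{K'}$ vanishes for $|t|>\delta/2$ and is simple along the positive conormals of $t=\pm\delta/2$. It is therefore a shift of $\FF_{L_0\times[-\delta/2,\delta/2)}$. Over $|t|\leq\delta/2$, the covector $dt$ lies in the microsupport of $\cF$ only at $C\times\{0\}$. So $\mu$ is supported on $C$, and the microlocal Morse lemma \cite[Section 5.4]{KS} identifies $\Hom^*(\cF_{K'},\cF)$ with a shift of $H^*(C;\mu)$. Theorem~\ref{thm:NZ} now gives (2).
\end{proof}

The complex $\mu$ can be computed from a generating function even if one exists only after pullback. Let $U$ be an open neighborhood of $C$ in $L_0$, let $Z$ be a manifold, and let $N\subset U\times Z$ be open. Write $q\colon N\to U$ for the projection, and suppose that $C'=q^{-1}(C)$ is connected. Regard $Z$ as the zero section of $T^*Z$.

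\begin{lemma}\label{lem:gf}
Let $\Lambda'$ be a connected neighborhood of $C'$ in $(\Lambda\times Z)\cap T^*N$. Let $f$ be a generating function for $\Lambda'$, normalized to vanish on $\Crit f\cong C'$. Then $q^*\mu$ is isomorphic to a shift of $\Gamma_{\{f\geq0\}}(\FF)|_{\Crit f}$.
\end{lemma}

\begin{proof}
We pull $\cF$ back to $N\times\RR$ without changing its name, so that $\phi_t\cF=q^*\mu$. Let $V\subset N\times\RR^k$ be the domain of $f$. Let $\pi$ denote the projection $V\to N$, and also its product with $\RR$. Put $\cG=\FF_{\{t\geq f\}}$ on $V\times\RR$. The kernel of $\cG\to\FF_{\{t=f\}}$ has microsupport in $\{\tau\leq0\}$. Hence $\phi_t\cG=\Gamma_{\{f\geq0\}}(\FF)|_{f=0}$, which is supported on $\Crit f$.

Let $\cK$ be the restriction of $\mathcal{H}om(\cG,\pi^!\cF)$ to the graph $\{t=f\}$. It computes $\mu hom(\cG,\pi^!\cF)$ at the covectors $d(t-f)$. The two complexes are simple, and since $\Xi$ is cut out transversely, their microsupports meet cleanly along the rays over $\Xi$. For such a pair, $\mu hom$ is a shifted local system of rank one on the intersection \cite[Section 4]{Ike}. Our field is $\FF$ and $\Xi$ is connected, so $\cK\cong\FF_\Xi[-j]$ for some $j$. Its generator is a morphism $\cG\to\pi^!\cF[j]$, defined near the graph. Applying $\phi_t$ and adjunction gives
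\begin{equation}\label{eq:compare}
\pi_!\phi_t\cG\longrightarrow\phi_t\cF[j].
\end{equation}

We check that \eqref{eq:compare} is an isomorphism at each $x\in C'$. Let $(x,v)$ be the critical point over $x$, and let $\xi$ be the covector $dt$ at $(x,0)$. The construction above gives a map
\[ H^j(\cK)_{(x,v)}\longrightarrow\Hom\bigl((\phi_t\cG)_{(x,v)},(\phi_t\cF)_x[j]\bigr) \]
which is defined for every complex $\cF$ and is natural in $\cF$. Both sides vanish if the microsupport of $\cF$ misses $\xi$. So the map depends only on the image of $\cF$ in the localized category $D^b(N\times\RR;\xi)$. In that category, simple sheaves along a given Lagrangian are unique up to shift \cite[Section 7.5]{KS}. We may therefore choose a convenient model for $\cF$.

Shrink $N$ around $x$, and extend the germ of $f$ at $(x,v)$ to a function $\tilde f$ on $N\times S^k$. A generic extension has no other critical point on $\{x\}\times S^k$. Then $\cF=\pi_!\FF_{\{t\geq\tilde f\}}$ is a model, by \cite[Corollary 7.5.12]{KS}. By proper base change, the unit $\FF_{\{t\geq\tilde f\}}\to\pi^!\cF$ induces an isomorphism $(\phi_t\cG)_{(x,v)}\to(\phi_t\cF)_x$. If these stalks vanish, there is nothing to prove. Otherwise the germ of the unit is nonzero, so it is the generator of the stalk of $\cK$.
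\end{proof}

\subsection{Localization in the presence of a real polarization modulo two}

For a submersion $q$, the stalk of $q_!q^!\FF$ at a point is the homology of the fibre, with $H_j$ in degree $-j$. The counit $q_!q^!\FF\to\FF$ is the augmentation.

\begin{definition}\label{def:mod2}
The normal polarization is \emph{stably real modulo two} along $C$ if there are a neighborhood $U$ of $C$ in $L_0$, a real analytic manifold $Z$, and an open set $N\subset U\times Z$ whose projection $q\colon N\to U$ satisfies the following.
\begin{enumerate}
\item The fibres of $q$ are nonempty and connected.
\item Over $q^{-1}(C)$, the bundles $q^*TL_0$ and $q^*TL_1$ are stably homotopic as Lagrangian subbundles of $q^*TM$.
\item The counit $q_!q^!\FF_U\to\FF_U$ has a right inverse.
\end{enumerate}
\end{definition}

When $Z$ is a point, this says that a neighborhood of $C$ has a stable normal real polarization in the sense of \cite{AHM}.

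\begin{proof}[Proof of Theorem~\ref{thm:localization}]
Call a bounded complex of $\FF[\ZZ/2\ZZ]$-modules \emph{negligible} if its equivariant cohomology vanishes in large degrees. By periodicity, it then vanishes in every degree above the top degree of the complex.

Fix a component $C$, choose $q$ as in Definition~\ref{def:mod2}, and put $C'=q^{-1}(C)$. Since $q$ is open with connected fibres, $C'$ is connected and $H^1(C;\ZZ)\to H^1(C';\ZZ)$ is injective. Condition (2) therefore shows that $\Lambda$ has zero Maslov class, and Proposition~\ref{prop:mu} supplies $\mu$. Condition (2) also shows that the stable Gauss map of $\Lambda\times Z$ is null-homotopic near $C'$. So a neighborhood of $C'$ has a real analytic generating function $f\colon V\to\RR$, which we normalize to vanish on $\Crit f\cong C'$.

Complexify $V$, $f$, and $Z$. Near $C'$, the pair $(V_\CC,f_\CC)$ is a real critical chart for $S\times Z_\CC$. By Lemma~\ref{lem:P}, the complex $\phi_{f_\CC}|_{C'}$ is equivariantly a shift of $q^*(P|_C)$. Restriction to the fixed set gives an equivariant morphism
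\[ \Gamma_{\{\re f_\CC\geq0\}}(\FF_{V_\CC})|_{C'}\longrightarrow\Gamma_{\{f\geq0\}}(\FF_V)|_{C'}. \]
On a stalk, this restricts the cochains of the pair $(B,B\cap\{\re f_\CC<0\})$, for a small invariant ball $B$, to those of the fixed pair. The classical localization theorem says that its cone is negligible. Together with Lemma~\ref{lem:gf}, and the fact that $q^!$ is a shift of $q^*$, this gives an equivariant morphism
\[ \rho\colon q^!(P|_C)\longrightarrow q^!\mu[m] \]
whose cone has negligible stalks. Here $m$ is an integer and the action on $\mu$ is trivial.

We now descend $\rho$ to $C$. Using condition (3) and the projection formula, form the composition
\[ \bar\rho\colon P|_C\longrightarrow P|_C\otimes q_!q^!\FF=q_!q^!(P|_C)\xrightarrow{\ q_!\rho\ }q_!q^!\mu[m]\longrightarrow\mu[m]. \]
At $x\in C$, the first map is given by a class in $H_0(q^{-1}(x))$ of augmentation one. The fibre is connected, so this is the class of a point $z$. Hence $\bar\rho_x$ is a shift of $\rho_z$, and the cone of $\bar\rho$ has negligible stalks. Since $C$ has finite dimension, $\bar\rho$ is an isomorphism on equivariant cohomology in large degrees. Thus, for $j\gg0$,
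\[ \dim H^j_{\ZZ/2\ZZ}(C;P|_C)=\dim H^*(C;\mu)=\dim\HF_\loc(L_0,L_1;C). \]

Finally, $\sigma$ acts freely on the complement of $L_0\cap L_1$ in the finite-dimensional space $S$. So for $j\gg0$ restriction gives
\[ H^j_{\ZZ/2\ZZ}(S;P)\cong\bigoplus_CH^j_{\ZZ/2\ZZ}(C;P|_C). \]
Inverting $\theta$ in the Borel spectral sequence $H^*(S;P)\otimes\FF[\theta]\rightrightarrows H^*_{\ZZ/2\ZZ}(S;P)$ completes the proof.
\end{proof}

\section{Abouzaid and Manolescu's construction}\label{sec:construction}

We recall the definitions from \cite{AM}. Fix a Heegaard splitting $Y=H_0\cup_\Sigma H_1$ of genus $g\geq3$.

\subsection{The unframed theory}
The irreducible $\SL$ characters of $\pi_1(\Sigma)$ form a complex manifold $X$, with Goldman's symplectic form $\Omega(\alpha,\beta)=\int_\Sigma\operatorname{tr}(\alpha\wedge\beta)$. Those which extend over $H_i$ form a Lagrangian $\LL_i$. The intersection $S$ consists of the irreducible characters of $\pi_1(Y)$, and $\HP^*(Y)$ is the hypercohomology of the integral perverse sheaf on $S$. In particular $\HP^*(Y;\FF)=H^*(S;P)$.

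The groups $\HP^*_\tau(K)$ of \cite{CM} are defined in the same way from a twice-punctured Heegaard surface, with trace $\tau$ prescribed around the punctures. There $S$ consists of the irreducible characters of the knot group with meridional trace $\tau$.

\subsection{The framed theory}
Let $\Sigma^\#=\Sigma\#T^2$, and let
\[ X=\Bigl\{(A_j,B_j)\in\SL^{2g+2}:\prod_j[A_j,B_j]=-I\Bigr\}\Big/\text{conjugation}. \]
This is a complex symplectic manifold. The compression body $H_i\,\natural\,(T^2\times[0,1])$ defines a Lagrangian $\LL_i$, along which the two holonomies on $T^2$ anticommute. Any anticommuting pair is conjugate to a fixed pair in $\SU(2)$, whose stabilizer is $\{\pm I\}$. This normalization gives
\begin{equation}\label{eq:framed}
\LL_i=\Hom(\pi_1(H_i),\SL)\cong\SL^g,\qquad S=\Hom(\pi_1(Y),\SL).
\end{equation}
The resulting hypercohomology is $\HP^*_\#(Y)$. We have $\HP^*(S^3)=0$ and $\HP^*_\#(S^3)=\ZZ$.

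\section{The Cartan involution and instanton homology}\label{sec:cartan}

\subsection{The involution and its fixed sets}\label{sec:fixed}

Composition with $A\mapsto(A^*)^{-1}$ defines an antiholomorphic involution $\sigma$ on each manifold $X$ of Section~\ref{sec:construction}. It preserves the Lagrangians and conjugates both the trace functions and $\Omega$. So each construction yields a real triple. The $\SU(2)$ points of $X$ form a submanifold of real dimension $\dim_\CC X$, and hence an open subset of the fixed set. At such a point, the tangent and normal directions are given by cocycles with values in skew-Hermitian and Hermitian matrices respectively.

For the rest of this section we use the framed triple. By \eqref{eq:framed}, we have $L_i\cong\SU(2)^g$ and $L_0\cap L_1=R(Y)$, which we abbreviate to $R$. Both Lagrangians lie in the $\SU(2)$ component of the fixed set, and we let $M$ denote this component. By the Narasimhan--Seshadri theorem, $M$ is the moduli space of stable bundles on $\Sigma^\#$ of rank two and fixed odd determinant. It is closed, simply connected, and monotone with minimal Chern number two. Its integral cohomology is torsion-free, and $[\omega]$ spans $H^2(M;\RR)$; see \cite{AB}.

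Daemi, Fukaya, and Lipyanskiy proved the Atiyah--Floer conjecture in this setting \cite{DFL}:
\begin{equation}\label{eq:AF}
I^\#(Y;\ZZ)\cong\HF(L_0,L_1;\ZZ).
\end{equation}

\subsection{Real structures}\label{sec:real}

Put $W=L_0\cup L_1\subset M$. We begin by computing the tangent bundle over $W$.

\begin{lemma}\label{lem:tangent}
Every complex line bundle on $M$ is trivial over $W$. There is a class $x\in K^0(W)$ of rank zero such that $[TM|_W]-3g=\psi^2x$.
\end{lemma}

\begin{proof}
Since each $L_i$ is two-connected, $H^2(W;\ZZ)\cong H^1(R;\ZZ)$, which is torsion-free. Every two-cycle in $W$ is homologous to a sum of piecewise smooth chains in $L_0$ and $L_1$, so $[\omega]|_W=0$. This proves the first claim.

Let $E$ be a universal bundle on $\Sigma^\#\times M$, let $\pi$ be the projection to $M$, and write $\det E=A\boxtimes B$. The bundle of traceless endomorphisms satisfies
\[ [TM]=-\pi_!(\operatorname{End}_0E),\qquad[\operatorname{End}_0E]=\psi^2E\otimes(\det E)^{-1}+1. \]
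Thus $[TM]$ differs from $-B^{-1}\otimes\pi_!(\psi^2E\otimes A^{-1})$ by an integer. Let $E_0$ be the restriction of $E$ to $\{\mathrm{pt}\}\times M$, and let $e=\chi(A^{-1})$. By Grothendieck--Riemann--Roch,
\[ \ch_k\pi_!(\psi^2E\otimes A^{-1})=2^{k+1}\int_{\Sigma^\#}\ch_{k+1}E+2^ke\ch_kE_0. \]
Choose a line bundle $D$ on $\Sigma^\#$ with $\chi(D)=0$. The right side is then $\ch_k\psi^2\bigl(2\pi_!(E\otimes D)+eE_0\bigr)$. As $K^0(M)$ is torsion-free, $\pi_!(\psi^2E\otimes A^{-1})$ lies in the image of $\psi^2$. Now restrict to $W$, where $B$ is trivial.
\end{proof}

A trivialization of $TL_i$ gives a trivialization of $TM|_{L_i}=TL_i\otimes\CC$. Over $R$ the two trivializations differ by a map $\gamma\colon R\to U(3g)$, which carries $TL_0$ to $TL_1$. The two Lagrangian subbundles become stably homotopic after any pullback which kills $[\gamma]\in K^{-1}(R)$. We let $\psi^2$ act on $K^{-1}(R)$ by viewing it as the reduced $K$-theory of the suspension of $R_+$.

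\begin{proposition}\label{prop:adams}
If $H_1(Y;\FF)=0$, then $[\gamma]=\psi^2y$ for a class $y$ represented by a map from $R$ to the stable special unitary group $\SU$.
\end{proposition}

\begin{proof}
The Mayer--Vietoris sequence
\[ K^{-1}(L_0)\oplus K^{-1}(L_1)\xrightarrow{\ r\ }K^{-1}(R)\xrightarrow{\ \partial\ }K^0(W)\longrightarrow K^0(L_0)\oplus K^0(L_1) \]
commutes with $\psi^2$. With a suitable sign convention, $\partial[\gamma]=[TM|_W]-3g=\psi^2x$. This class vanishes on each $L_i$. Since $K^0(L_i)$ is torsion-free, $\psi^2$ is injective on it, so $x|_{L_i}=0$. Hence $x=\partial y'$ for some $y'$, and $[\gamma]-\psi^2y'$ lies in the image of $r$.

For $b\in\pi_1(Y)$, evaluation at $b$ is a map $R\to\SU(2)$ and defines a class $\beta(b)\in K^{-1}(R)$. The map $\beta$ is a homomorphism, so it factors through $H_1(Y;\ZZ)$, which has odd order. The ring $K^*(L_i)$ is the exterior algebra on the evaluation classes of free generators of $\pi_1(H_i)$. The image of $r$ is therefore spanned by products of classes $\beta(b)$, and consists of odd torsion. On the graded pieces of the skeletal filtration $\psi^2$ acts by powers of two, so it is bijective on odd torsion. It follows that $[\gamma]=\psi^2y$ for some $y$.

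The determinant of $\gamma$ is a class in $H^1(R;\ZZ)\cong H^2(W;\ZZ)$ corresponding to $c_1(TM|_W)$, which is zero by Lemma~\ref{lem:tangent}. It is twice the determinant of $y$, so the latter vanishes as well.
\end{proof}

Let $\psi\colon\SU\to\SU$ represent $\psi^2$, and let $G$ be its homotopy fibre. Thus $\Omega\SU\to G\to\SU$ is the pullback of the path fibration along $\psi$.

\begin{lemma}\label{lem:LH}
The restriction $H^*(G;\FF)\to H^*(\Omega\SU;\FF)$ is surjective.
\end{lemma}

\begin{proof}
The map $\psi$ is obtained by looping a self-map of $B\SU$. So the fibration is a loop fibration, and its homology Serre spectral sequence is multiplicative. Under Bott periodicity, $\Omega\psi\colon BU\to BU$ represents $2\psi^2$. By the splitting principle, the total Chern class of any class in the image of $\psi^2$ is $1$ modulo two. Hence $\Omega\psi$ is zero on reduced mod two homology.

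The ring $H_*(\SU)$ is generated by homology suspensions of classes $b\in\widetilde H_*(\Omega\SU)$. There is a map from the path fibration to $G$ which covers the identity of $\SU$ and restricts to $\Omega\psi$ on fibres. It shows that the suspension of $b$ transgresses to $(\Omega\psi)_*b=0$. All multiplicative generators are therefore permanent cycles, and the spectral sequence collapses.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Let $C$ be a component of $R$, and choose a neighborhood $U\subset L_0$ which deformation retracts to it. Fix $m>\dim U$. By Proposition~\ref{prop:adams}, after stabilization and homotopy $\gamma|_C$ extends to a smooth map $\gamma\colon U\to\SU(n)$ which is stably homotopic to $\psi\circ y$. We may assume that $n>m+1$.

We approximate the pullback of the path fibration by broken geodesics. Give $\SU(n)$ a bi-invariant metric, let $Z=\SU(n)^{k-1}$, and set
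\[ N=\Bigl\{(u,g_1,\dots,g_{k-1})\in U\times Z:\ k\sum_{j=1}^kd(g_{j-1},g_j)^2<c\Bigr\},\qquad g_0=I,\quad g_k=\gamma(u). \]
For $k\gg c$, consecutive points are joined by unique minimal geodesics. The fibre $N_u$ is then homotopy equivalent to the space of paths from $I$ to $\gamma(u)$ of energy less than $c$ \cite[Section 16]{Milnor}. Since $\SU(n)$ has positive Ricci curvature, the index of a geodesic tends to infinity with its length, uniformly in the endpoints \cite[Section 19]{Milnor}. So for large $c$ the map $N_u\to\Omega\SU$ is an isomorphism on $H_j$ for all $j\leq m$ and all $u$. This gives condition (1) of Definition~\ref{def:mod2}. The broken geodesics form a null-homotopy of $\gamma\circ q$, which gives condition (2).

By Lemma~\ref{lem:LH}, there are classes $\alpha_l\in H^{j_l}(N)$, including $\alpha_0=1$, which restrict to a basis of $H^{\leq m}(N_u)$ for every $u$. Each defines a morphism $q_!q^!\FF\to\FF[j_l]$, and $\alpha_0$ defines the counit. Checking on stalks, we see that together they give an isomorphism
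\[ \tau_{\geq-m}\,q_!q^!\FF\cong\bigoplus_l\FF[j_l]. \]
The obstruction to lifting the inclusion of the zeroth summand to $q_!q^!\FF$ lies in $H^1(U;\tau_{<-m}\,q_!q^!\FF)$. This group vanishes because $m>\dim U$, which proves condition (3).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:instanton}}

\begin{proof}[Proof of Theorem~\ref{thm:instanton}]
By Theorem~\ref{thm:real}, we may apply Theorem~\ref{thm:localization} to the framed triple. This gives the spectral sequence and the first inequality. The Lagrangians $L_i$ are simply connected and have minimal Maslov number four, so (L3) gives $\dim I^\#_\loc(Y)\geq\dim\HF(L_0,L_1)$. The second inequality follows from \eqref{eq:AF} and the universal coefficient theorem.
\end{proof}

\begin{remark}
The hypothesis $H_1(Y;\FF)=0$ was used only to dispose of the image of $r$ in Proposition~\ref{prop:adams}. We expect Theorem~\ref{thm:instanton} to hold for all $Y$, but have not proved this.
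\end{remark}

\section{The fundamental class of the fixed set}\label{sec:zero}

In this section $(X,\LL_0,\LL_1)$ is any real triple satisfying the hypothesis of Theorem~\ref{thm:zero}. We write $R=L_0\cap L_1$, with inclusion $\iota\colon R\to S$. By Lemma~\ref{lem:P}(1), we may and do build $P$ from the half-planes $\{\im f\geq0\}$. For a real chart, this set contains the entire fixed locus.

\subsection{Construction of the class}

Near a point of $R$, choose real analytic Darboux coordinates in which $L_0$ is the zero section and $L_1$ is the graph of $df$, with $f$ vanishing at the point. Their complexification is a real chart $(V,f)$ with $V\subset\LL_0$. For any real chart of dimension $n$, the Thom class of the fixed set $V_\RR$ is a morphism $\FF_{V_\RR}\to\FF_V[n]$. It factors canonically through $\Gamma_{\{\im f\geq0\}}\FF_V[n]$. Restricting to $\Crit f$ gives
\[ c_f\colon\FF_{R\cap V}\longrightarrow P|_{\Crit f}. \]

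\begin{lemma}\label{lem:glue}
The morphisms $c_f$ associated to real Darboux charts glue to a class $c\in H^0(R;\iota^!P)$.
\end{lemma}

\begin{proof}
On a stratum of $S$ of complex dimension $d$, the $!$-restriction of $P$ is locally constant and lies in degrees at least $-d$. The real points of the stratum have real codimension at least $d$. Hence $\iota^!P$ lies in nonnegative degrees, and it is enough to show that the $c_f$ agree locally.

First consider a stabilization $f+Q$ with $Q=\sum\pm z_j^2$. Thom classes are multiplicative, so the Thom--Sebastiani map sends $c_f\boxtimes c_Q$ to $c_{f+Q}$. The two components of $\{\im(\pm z^2)<0\}\subset\CC$ lie on opposite sides of the real axis. Thus $c_{\pm z^2}$, and hence $c_Q$, is the generator. It follows that \eqref{eq:TS} sends $c_f$ to $c_{f+Q}$.

Every real embedding of charts $(V,f)\subset(\tilde V,\tilde f)$ is locally such a stabilization. To see this, choose real coordinates $(x,z)$ with $V=\{z=0\}$. Since the critical schemes agree, the terms of $\tilde f$ linear in $z$ have coefficients in the ideal $(df)$. A real change of $x$, linear in $z$, removes them. The Hessian in $z$ is then nondegenerate, and the real analytic Morse lemma with parameters applies.

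Finally, let $(V,f)$ and $(V,f')$ come from two choices of Darboux coordinates. They represent the same d-critical structure, so $f'=f+\sum a_{jk}\,\partial_jf\,\partial_kf$. By averaging, we may take the $a_{jk}$ to be real. The maps
\[ x\mapsto(x,0,0),\qquad x\mapsto\Bigl(x,\ (\partial_jf)_j,\ \bigl(\textstyle\sum_ka_{jk}\partial_kf\bigr)_j\Bigr) \]
are real embeddings of $(V,f)$ and $(V,f')$ into $(V\times\CC^{2n},f+\sum y_jz_j)$. Therefore $c_f=c_{f'}$.
\end{proof}

\subsection{Nonvanishing}

\begin{lemma}\label{lem:nonzero}
The germ of $c$ at every point of $R$ is nonzero.
\end{lemma}

\begin{proof}
We work in a real chart centered at $0\in\CC^n$. The case $n=0$ is trivial, so let $n\geq1$, and suppose that the germ vanishes. The complex $\Gamma_{\{\im f\geq0\}}\FF$ has zero stalk at regular points of $\{\im f=0\}$. So there is an exact triangle
\[ \FF_{\{\im f>0\}}[n]\longrightarrow\Gamma_{\{\im f\geq0\}}\FF[n]\longrightarrow P. \]
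Near $0$ the Thom class of $\RR^n$ therefore factors through $\FF_{\{\im f>0\}}[n]$, and restricts to zero on $A=\{\im f\leq0\}$. The Thom class is the coboundary of the generator $\lambda\in\widetilde H^{n-1}(\CC^n\setminus\RR^n)$. Hence near $0$ the restriction of $\lambda$ to $A\setminus\RR^n$ extends over $A$. For a small enough box
\[ B=\{|\re z|\leq2\epsilon,\ |\im z|\leq\epsilon\}, \]
it follows that $\lambda$ vanishes on $(A\cap B)\setminus\RR^n$. It then vanishes on an open neighborhood $O$ of this set in $B\setminus\RR^n$.

For $\delta>0$, consider the pluriharmonic function
\[ h=\im\Bigl(f+\sqrt{-1}\,\delta\sum z_j^2\Bigr)=\im f+\delta\bigl(|\re z|^2-|\im z|^2\bigr), \]
and put $A_\delta=\partial B\cap\{h\leq0\}$. Points of $A_\delta$ with $|\re z|=2\epsilon$ have $\im f<0$, so they lie in $O$. Points of $A_\delta$ with $|\im z|=\epsilon$ have $\im f\leq\delta\epsilon^2$, so by compactness they lie in $O$ for small $\delta$. Thus $\lambda|_{A_\delta}=0$. By Alexander duality in $\partial B$, the sphere $\partial B\cap\RR^n$ bounds in $\partial B\cap\{h>0\}$.

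Let $B'$ be a slightly larger convex open set, and write $B'_s=B'\cap\{h>-s\}$. We have shown that the disk $D=B\cap\RR^n$ represents zero in $H_n(B',B'_0)$. Each $B'_s$ is a sublevel set of a plurisubharmonic function, so it is Runge in $B'$. By the theorem of Andreotti and Narasimhan \cite{AN}, $H_{n+1}(B',B'_s)=0$. The exact sequence of the triple now shows that $D$ represents zero in $H_n(B'_s,B'_0)$ for every $s>0$.

On the other hand, the Hessian of $f$ at $0$ is real symmetric, so adding $2\sqrt{-1}\,\delta I$ makes it invertible. Thus $0$ is a nondegenerate critical point of $h$, of index $n$. For small $s$, its local descending disk is a closed submanifold of $B'_s$ disjoint from $B'_0$. Since $h|_D=\delta|z|^2$, this disk meets $D$ only at $0$, and does so transversely. Intersection with it is a homomorphism $H_n(B'_s,B'_0)\to\FF$ which is nonzero on $D$. This is a contradiction.
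\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Let $C_1,\dots,C_l$ be compact components of $R$. By Lemmas~\ref{lem:glue} and~\ref{lem:nonzero}, each $H^0(C_j;\iota^!P)$ is nonzero. Since $C_j$ is compact and $P$ is self-dual, Verdier duality gives $H^0(C_j;P|_{C_j})\neq0$.

Regard $P$ as a perverse sheaf on $\CC^r$. Let $D\subset\RR^r$ be a closed ball containing all the $C_j$. Each $C_j$ is open and closed in $S\cap D$, so $\dim H^0(D;P|_D)\geq l$. It remains to see that $H^0(\CC^r;P)\to H^0(D;P|_D)$ is surjective.

Open ellipsoids form a neighborhood basis of $D$, so every class on $D$ extends to one of them. We may take this ellipsoid to be a regular sublevel set of a strictly convex quadratic function which is Morse on a stratification adapted to $P$. Such a function is strictly plurisubharmonic. On a stratum of complex dimension $d$, its critical points therefore have index at most $d$, while the normal Morse data of $P$ lie in degree $-d$. So passing a critical value contributes relative cohomology only in degrees at most zero; compare \cite[Chapter 6]{Schurmann}. Every class in degree zero thus extends over successive sublevel sets, and hence over $\CC^r$.
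\end{proof}

\subsection{Proof of Theorem~\ref{thm:detect}}

\begin{proof}[Proof of Theorem~\ref{thm:detect}]
The invariants of $S^3$ were recalled in Section~\ref{sec:construction}, and the unknot has no irreducible characters. For the converses it suffices to work over $\FF$.

(1) Let $Y\neq S^3$ be an integer homology sphere. By geometrization, it has a prime summand $Y_1\neq S^3$ which is Seifert fibered, toroidal, or hyperbolic. In the first two cases $Y_1$, and hence $Y$, has an irreducible $\SU(2)$ representation; see \cite[Theorem 1.1 and the proof of Corollary 1.2]{LPZ}. The only reducible $\SL$ representation of $\pi_1(Y)$ is the trivial one, and it is isolated because $H^1(Y;\CC)=0$. So $S$ is closed in the full character variety. Trace functions embed it as a closed subset of $\CC^r$, on which $\sigma$ is complex conjugation. Its $\SU(2)$ points form a nonempty compact set, which is open in $L_0\cap L_1$ by Section~\ref{sec:fixed}. Theorem~\ref{thm:zero} gives $\HP^0(Y;\FF)\neq0$.

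If $Y_1$ is hyperbolic, lift its holonomy to $\SL$ and extend it trivially over the other summands to a representation $\rho$. Weil's infinitesimal rigidity theorem and the Mayer--Vietoris sequence give $H^1(Y;\operatorname{ad}\rho)=0$. So $\LL_0$ and $\LL_1$ meet transversely at $\rho$, and this point contributes a summand $\FF$ to $\HP^0(Y;\FF)$.

(2) Suppose that $\HP^*_\#(Y;\FF)$ has dimension one. Identifying $\SL$ with the complexified three-sphere shows that the framed triple satisfies the hypothesis of Theorem~\ref{thm:zero}. Hence $R(Y)$ is connected.

Multiplication by a nontrivial character $\pi_1(Y)\to\{\pm I\}$ would define a holomorphic symplectic involution of the framed triple, acting freely on $S$. The equivariant cohomology of $P$ for this action would vanish in large degrees. This is impossible, since its Borel spectral sequence has a single row, which is nonzero in every nonnegative degree. So $H_1(Y;\ZZ)$ is finite. The trivial representation is then isolated in $R(Y)$, and by connectedness it is the only point.

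It follows that $Y$ is an integer homology sphere with no irreducible $\SU(2)$ representation. If $Y\neq S^3$, it has a hyperbolic summand, and we take $\rho$ as in (1). The trivial representation and the orbit of $\rho$ are distinct components of $S$ along which the Lagrangians meet cleanly. On each, $P$ is a shift of the constant sheaf. Then $\dim\HP^*_\#(Y;\FF)\geq2$, a contradiction.

(3) Let $K$ be a nontrivial knot. There is one reducible character with meridional trace zero. It is not a limit of irreducible characters, because $\Delta_K(-1)\neq0$ \cite[Section 6]{CCGLS}. So, as in (1), $S$ is a closed subset of $\CC^r$ whose $\SU(2)$ points are compact and open in $L_0\cap L_1$. Kronheimer and Mrowka proved that $K$ has an irreducible $\SU(2)$ representation with meridional trace zero \cite[Corollary 7.17]{KM}. Theorem~\ref{thm:zero} gives $\HP^0_{\tau=0}(K;\FF)\neq0$.
\end{proof}

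\begin{thebibliography}{BBDJS}

\bibitem[ACGK]{ACGK} M. Abouzaid, S. Courte, S. Guillermou, and T. Kragh, \emph{Twisted generating functions and the nearby Lagrangian conjecture}, Duke Math. J. 174 (2025).

\bibitem[AM]{AM} M. Abouzaid and C. Manolescu, \emph{A sheaf-theoretic model for $\SL$ Floer homology}, J. Eur. Math. Soc. 22 (2020), 3641--3695.

\bibitem[AHM]{AHM} A. Alishahi, K. Hendricks, and C. Y. Mak, \emph{Symmetries of symplectic Khovanov--Rozansky homology}, arXiv:2611.23437.

\bibitem[AN]{AN} A. Andreotti and R. Narasimhan, \emph{A topological property of Runge pairs}, Ann. of Math. 76 (1962).

\bibitem[AB]{AB} M. F. Atiyah and R. Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A 308 (1983).

\bibitem[BBDJS]{BBDJS} C. Brav, V. Bussi, D. Dupont, D. Joyce, and B. Szendr\H{o}i, \emph{Symmetries and stabilization for sheaves of vanishing cycles}, J. Singul. 11 (2015).

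\bibitem[Bus]{Bussi} V. Bussi, \emph{Categorification of Lagrangian intersections on complex symplectic manifolds using perverse sheaves of vanishing cycles}, arXiv:1404.1329.

\bibitem[CCGLS]{CCGLS} D. Cooper, M. Culler, H. Gillet, D. D. Long, and P. B. Shalen, \emph{Plane curves associated to character varieties of 3-manifolds}, Invent. Math. 118 (1994).

\bibitem[CM]{CM} L. C\^ot\'e and C. Manolescu, \emph{A sheaf-theoretic $\SL$ Floer homology for knots}, Proc. Lond. Math. Soc. 119 (2019).

\bibitem[DFL]{DFL} A. Daemi, K. Fukaya, and M. Lipyanskiy, \emph{Lagrangians, $\mathrm{SO}(3)$-instantons and the Atiyah--Floer conjecture}, arXiv preprint, 2021.

\bibitem[DKS]{DKS} R. Detcherry, E. Kalfagianni, and A. S. Sikora, \emph{Kauffman bracket skein modules of small 3-manifolds}, arXiv:2305.16188.

\bibitem[Flo]{Floer} A. Floer, \emph{Symplectic fixed points and holomorphic spheres}, Comm. Math. Phys. 120 (1989).

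\bibitem[GPS]{GPS} S. Ganatra, J. Pardon, and V. Shende, \emph{Microlocal Morse theory of wrapped Fukaya categories}, Ann. of Math. 199 (2024).

\bibitem[Gir]{Giroux} E. Giroux, \emph{Formes g\'en\'eratrices d'immersions lagrangiennes dans un espace cotangent}, Lecture Notes in Math. 1416, Springer, 1990.

\bibitem[Gui]{Guillermou} S. Guillermou, \emph{Sheaves and symplectic geometry of cotangent bundles}, Ast\'erisque 440 (2023).

\bibitem[GKS]{GKS} S. Guillermou, M. Kashiwara, and P. Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. 161 (2012).

\bibitem[Ike]{Ike} Y. Ike, \emph{Compact exact Lagrangian intersections in cotangent bundles via sheaf quantization}, Publ. Res. Inst. Math. Sci. 55 (2019).

\bibitem[Jed]{Jeddi} A. Jeddi, \emph{Preuve d'une conjecture de Palamodov}, Topology 41 (2002).

\bibitem[Joy]{Joyce} D. Joyce, \emph{A classical model for derived critical loci}, J. Differential Geom. 101 (2015).

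\bibitem[KaM]{KapM} M. Kapovich and J. J. Millson, \emph{On representation varieties of 3-manifold groups}, Geom. Topol. 21 (2017).

\bibitem[KS]{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[KrM]{KM} P. B. Kronheimer and T. S. Mrowka, \emph{Knots, sutures, and excision}, J. Differential Geom. 84 (2010).

\bibitem[Lar]{Large} T. Large, \emph{Equivariant Floer theory and double covers of three-manifolds}, arXiv preprint, 2019.

\bibitem[Lat]{Latour} F. Latour, \emph{Transversales lagrangiennes, p\'eriodicit\'e de Bott et formes g\'en\'eratrices pour une immersion lagrangienne dans un cotangent}, Ann. Sci. \'Ecole Norm. Sup. 24 (1991).

\bibitem[LPZ]{LPZ} T. Lidman, J. Pinz\'on-Caicedo, and R. Zentner, \emph{Toroidal integer homology three-spheres have irreducible $\SU(2)$-representations}, J. Topol. 16 (2023); arXiv:2101.02621.

\bibitem[Mas]{Massey} D. B. Massey, \emph{The Sebastiani--Thom isomorphism in the derived category}, Compositio Math. 125 (2001).

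\bibitem[Mil]{Milnor} J. Milnor, \emph{Morse theory}, Princeton University Press, 1963.

\bibitem[Nad]{Nadler} D. Nadler, \emph{Microlocal branes are constructible sheaves}, Selecta Math. 15 (2009).

\bibitem[NZ]{NZ} D. Nadler and E. Zaslow, \emph{Constructible sheaves and the Fukaya category}, J. Amer. Math. Soc. 22 (2009).

\bibitem[Nei]{Neithalath} I. Neithalath, \emph{$\SL$ Floer homology for surgeries on some knots}, arXiv preprint.

\bibitem[Poz]{Pozniak} M. Po\'zniak, \emph{Floer homology, Novikov rings and clean intersections}, Northern California Symplectic Geometry Seminar, Amer. Math. Soc., 1999.

\bibitem[Sch]{Schurmann} J. Sch\"urmann, \emph{Topology of singular spaces and constructible sheaves}, Birkh\"auser, 2003.

\bibitem[SS]{SS} P. Seidel and I. Smith, \emph{Localization for involutions in Floer cohomology}, Geom. Funct. Anal. 20 (2010).

\bibitem[Tre]{Treumann} D. Treumann, \emph{Smith theory and geometric Hecke algebras}, Math. Ann. 375 (2019).

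\bibitem[Wit]{Witten} E. Witten, \emph{Analytic continuation of Chern--Simons theory}, Chern--Simons gauge theory: 20 years after, Amer. Math. Soc., 2011.

\bibitem[Zen]{Zentner} R. Zentner, \emph{Integer homology 3-spheres admit irreducible representations in $\SL$}, Duke Math. J. 167 (2018).

\end{thebibliography}

\end{document}
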